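\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{question}[theorem]{Question}

\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Wr}{\operatorname{Wr}}
\newcommand{\cP}{\mathcal P}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fq}{\mathfrak q}
\newcommand{\SL}{\mathrm{SL}}

\title{The finite basis problem for the Lie algebra\\ of vector fields on the line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

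\begin{abstract}
Let $W_1$ be the Lie algebra of polynomial vector fields on the line over a field of characteristic zero. It is a long-standing problem whether the identities of $W_1$ follow from finitely many of them. We prove that they do. More generally, every variety of Lie algebras contained in the variety generated by $W_1$ is finitely based. Both statements are deduced from the Noetherianity of one module of differential polynomials. To prove this, we choose the coordinate in which the commutator of two generic vector fields is constant, and eliminate leading terms by a well-quasi-ordering method in which, as in the work of Ai and Shi on graph minors, an operator is required to preserve only the comparisons with one given leading term. The elements to which this method does not apply vanish on large diagonals, and we treat them by invariant theory.
\end{abstract}

\section{Introduction}\label{sec:intro}

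Kemer's theorem~\cite{Kem} states that the polynomial identities of an associative algebra over a field of characteristic zero all follow from finitely many of them. For Lie algebras the corresponding statement fails in positive characteristic, by examples of Vaughan-Lee~\cite{VL} and Drensky~\cite{Dre}. In characteristic zero it was proved for $\mathfrak{sl}_2$ by Razmyslov~\cite{Raz73} and for all finite-dimensional Lie algebras by Iltyakov~\cite{Ilt}. Throughout the paper, $K$ is a field of characteristic zero.

A \emph{T-ideal} is an ideal of the free Lie algebra of countable rank which is stable under all endomorphisms. The identities of a Lie algebra form a T-ideal, and the algebra is \emph{finitely based} if this T-ideal is generated, as a T-ideal, by finitely many elements. Every commutative algebra with a derivation $\partial$ is a Lie algebra under the bracket
\[
[f,g]=f\,\partial g-g\,\partial f .
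\]
For the polynomial ring in one variable this is the Lie algebra $W_1$ of vector fields on the line. It satisfies the standard identity of degree five,
\begin{equation}\label{eq:standard}
\sum_{\sigma\in S_4}\operatorname{sgn}(\sigma)\,[v_{\sigma(1)},[v_{\sigma(2)},[v_{\sigma(3)},[v_{\sigma(4)},v_5]]]]=0 .
\end{equation}
Finding a basis of its identities is an old problem; see~\cite{Raz,FKK}. Its qualitative form is the following.

\begin{problem}\label{prob}
Is $W_1$ finitely based?
\end{problem}

Razmyslov described the simple Lie algebras satisfying~\eqref{eq:standard}; see~\cite{Raz}. The free algebras of the variety generated by $W_1$ were studied by Kirillov, Kontsevich and Molev~\cite{KKM,Mol}. They have intermediate growth, which places them outside the theory for finite-dimensional algebras. Freitas, Koshlukov and Krasilnikov~\cite{FKK} determined the $\mathbb Z$-graded identities of $W_1$ and showed that these have no finite basis. The closest positive results known to us concern related structures. Dotsenko, Ismailov and Umirbaev~\cite{DIU} proved that every variety of Novikov algebras is finitely based, and Feigin, Kanel-Belov and Khoroshkin~\cite{FKBK} established Noetherianity for tensor products of modules of tensor fields.

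\subsection*{A finite basis theorem}

We answer Problem~\ref{prob} in the affirmative, in a stronger form.

\begin{theorem}\label{thm:main}
Every T-ideal which contains the identities of $W_1$ is finitely generated as a T-ideal. In particular, $W_1$ is finitely based, and so is every Lie algebra satisfying the identities of $W_1$.
\end{theorem}

Thus the variety generated by $W_1$ has the Specht property. It contains $\mathfrak{sl}_2$, the Witt algebra of Laurent polynomial vector fields, and the algebra of smooth vector fields on the circle when $K=\mathbb R$. It also contains the commutator algebra of every Novikov algebra, since free Novikov algebras consist of differential polynomials with the product $f\,\partial g$~\cite{DL}. Theorem~\ref{thm:main} applies to all of these. Our proof is not effective, and it does not decide whether~\eqref{eq:standard} alone is a basis.

\subsection*{A Noetherian module}

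Let $X=\{x_0,x_1,y_1,y_2,\dots\}$ be a set of letters. Let $\cP$ be the ring of differential polynomials over $K$ in the variables $v$ and $\dot v$, for $v\in X$. Let $F\subseteq\cP$ be the Lie subalgebra generated by $X$, and let $M\subseteq\cP$ be the span of the elements
\[
\ad v_1\cdots\ad v_k\,(\dot v)\qquad(k\ge0,\ v_1,\dots,v_k,v\in X).
\]
Let $d$ be the derivation, defined on differential polynomials in the undotted variables, which commutes with $\partial$ and satisfies $dv=\dot v$. Since $d[f,g]=[f,dg]-[g,df]$, we have $dF\subseteq M$. A \emph{substitution} is an endomorphism $\sigma$ of the differential algebra $\cP$ with $\sigma(v)\in F$ and $\sigma(\dot v)=d\sigma(v)$ for all $v\in X$. When we specify a substitution, letters that are not mentioned are fixed. A \emph{submodule} of $M$ is a subspace which is stable under $\ad F$ and under all substitutions.

\begin{theorem}\label{thm:module}
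The submodules of $M$ satisfy the ascending chain condition.
\end{theorem}

Theorem~\ref{thm:main} follows from Theorem~\ref{thm:module} by a version of Lewin's argument that a graded Noetherian algebra is finitely presented~\cite{Lew}. This allows us to compute with differential polynomials throughout, and never to derive one identity from others.

\subsection*{Leading terms and witnesses}

The use of well-quasi-orders in finite basis problems goes back to Cohen~\cite{Coh}. In its usual form it needs an order on monomials which is preserved by all the operators involved. In their work on the graph minor category, Ai and Shi~\cite[Section~3]{AS} showed that less is needed. To eliminate a leading term it suffices to have a \emph{witness}, an operator which preserves the comparisons with that one term. The witness may be chosen after the leading term is known, and it is found by colouring the distinguished positions of the leading term and applying a well-quasi-ordering theorem.

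We phrase our leading-term argument for $M$ in terms of witnesses. A highest weight vector of $M$ is written in terms of a solution of Hill's equation $D^2a=qa$, and each of its monomials has one distinguished factor, its \emph{mark}. We have no control over the effect of a substitution on the monomials whose mark belongs to the letter being replaced. But once the leading monomial is known, the substitutions can be chosen so that all such monomials stay below it. This produces witnesses whenever a numerical invariant, the \emph{excess}, is large. Elements of bounded excess correspond to polynomials which vanish when slightly more than half of their variables coincide. For these we combine a theorem of Li and Li~\cite{LL} with a Reynolds operator, used as in~\cite[Section~3]{Dra}.

\subsection*{Organisation}

In Section~\ref{sec:reduction} we deduce Theorem~\ref{thm:main} from Theorem~\ref{thm:module}. Section~\ref{sec:criterion} contains the leading-term criterion and an application to polynomials vanishing on diagonals. Normal elements and their excess are introduced in Section~\ref{sec:normal}. Sections~\ref{sec:large} and~\ref{sec:bounded} deal with large and bounded excess, and the latter completes the proof of Theorem~\ref{thm:module}. We end with open questions in Section~\ref{sec:conclusion}.

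\section{Identities and submodules}\label{sec:reduction}

\subsection{Preliminaries}

The derivatives of a polynomial at a point can be prescribed arbitrarily. Hence a Lie polynomial is an identity of $W_1$ if and only if it vanishes in $\cP$.

The \emph{degree in a letter} $v$ counts $v$ and $\dot v$ together. As $K$ is infinite, submodules are spanned by elements homogeneous in every letter. Given elements $f_v\in F$, let $\delta$ be the derivation of $\cP$ which commutes with $\partial$ and satisfies $\delta v=f_v$ and $\delta\dot v=df_v$. It is the coefficient of $\lambda$ in the substitution $v\mapsto v+\lambda f_v$, and so it preserves every submodule. In particular, submodules are closed under linearisation.

Let $A$ be the set of $g\in\cP$ such that multiplication by $g$ on $\cP$ is a linear combination of products of operators $\ad f$ with $f\in F$. Multiplication by an element of $A$ preserves $F$ and every submodule. We write $\Wr(f,g,h)$ for the Wronskian determinant. The following observation is classical; compare~\cite{Raz}.

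\begin{lemma}\label{lem:A}
If $f,g,h\in F$, then $\Wr(f,g,h)\in A$. If $f\in F$ and $g\in A$, then $f\,\partial g\in A$.
\end{lemma}

\begin{proof}
We have $\ad f\,\ad w=fw\,\partial^2-(\partial f)w\,\partial+(\partial f\,\partial w-f\,\partial^2w)$. Put $w=[g,h]$ and sum over the cyclic permutations of $f,g,h$. The coefficients of $\partial^2$ and $\partial$ become determinants with two equal rows, and the constant term becomes $-2\Wr(f,g,h)$. For the second assertion, the commutator of $\ad f$ with multiplication by $g$ is multiplication by $f\,\partial g$.
\end{proof}

\subsection{Deduction of Theorem~\ref{thm:main}}

\begin{proof}[Proof of Theorem~\ref{thm:main}, assuming Theorem~\ref{thm:module}]
Let $\mathbb L$ be the free Lie algebra on $X$, let $T\supseteq\mathbb L$ be the free associative algebra, and let $T^+$ be its augmentation ideal. The algebra $T$ acts on $\mathbb L$ and on $\cP$ by $v\cdot f=[v,f]$. Let $I$ be the annihilator of $\cP$. It is a homogeneous ideal contained in $T^+$.

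Define $\pi\colon T^+\to M$ by $\pi(pv)=p\cdot\dot v$ for $p\in T$ and $v\in X$. This is a surjection of left $T$-modules. Its kernel is $\bigoplus_v Iv=IT^+$, because the $\dot v$ are independent differential variables. By induction on the degree, $\pi(f)=df$ for $f\in\mathbb L$. Hence $\pi$ intertwines each endomorphism of $\mathbb L$, extended to $T$, with the corresponding substitution, and every substitution arises in this way.

For a T-ideal $\mathfrak a$, let $J(\mathfrak a)$ be the set of $p\in T^+$ with $p\cdot\mathbb L\subseteq\mathfrak a$. Equivalently, $p\cdot z\in\mathfrak a$ for a letter $z$ not occurring in $p$. So $J(\mathfrak a)$ is a two-sided ideal which is stable under the endomorphisms of $\mathbb L$. In particular it is homogeneous, and $\pi(J(\mathfrak a))$ is a submodule of $M$.

Now let $\mathfrak a\ne\mathbb L$ contain the identities of $W_1$, so that $I\subseteq J(\mathfrak a)$. By Theorem~\ref{thm:module}, the submodule $\pi(J(\mathfrak a))$ is generated by finitely many elements $\pi(p_i)$ with $p_i\in J(\mathfrak a)$. Let $\mathfrak b\subseteq\mathfrak a$ be the T-ideal generated by the elements $p_i\cdot z$, where $z$ occurs in no $p_i$. Then $\pi(J(\mathfrak b))=\pi(J(\mathfrak a))$, whence
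\[
J(\mathfrak a)=J(\mathfrak b)+IT^+\subseteq J(\mathfrak b)+J(\mathfrak a)T^+ .
\]
Induction on the degree gives $J(\mathfrak a)=J(\mathfrak b)$. The T-ideal $\mathfrak a$ is generated by multilinear elements of degree at least two. Each of them can be written as $p\cdot v$ with $v$ not occurring in $p$. Then $p\in J(\mathfrak a)=J(\mathfrak b)$, and so $\mathfrak a=\mathfrak b$.
\end{proof}

\section{The leading-term criterion}\label{sec:criterion}

\subsection{Witnesses}

Let $(M_t)$ be a family of vector spaces. Suppose that each $M_t$ lies in a space with a well-ordered basis, whose elements we call monomials. The orders for different $t$ need not be related. Let $\mathcal O$ be a set of linear maps between the spaces $M_t$. A \emph{system} is a family of subspaces of the $M_t$ which is stable under $\mathcal O$. A \emph{witness} from a monomial $\fm$ to a monomial $\fm'$ is a map in $\mathcal O$ which sends every element with leading monomial $\fm$ to an element with leading monomial $\fm'$. The next lemma is the elimination step in the proof of~\cite[Lemma~3.3]{AS}, over a field.

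\begin{lemma}\label{lem:witness}
Let $N_0\subsetneq N_1\subsetneq\cdots$ be systems. There are elements $f_k\in N_k\setminus N_{k-1}$, with leading monomials $\fm_k$, such that there is no witness from $\fm_i$ to $\fm_k$ for any $i<k$.
\end{lemma}

\begin{proof}
Choose $t$ such that $N_k$ and $N_{k-1}$ differ in $M_t$, and choose $f_k\in M_t$ in $N_k\setminus N_{k-1}$ with the least possible leading monomial. A witness would map $f_i$ to an element of $N_{k-1}$ with leading monomial $\fm_k$. Subtracting a multiple of this element from $f_k$ contradicts the choice of $f_k$.
\end{proof}

We use Higman's lemma~\cite{Hig}: finite words over a well-quasi-ordered alphabet are well-quasi-ordered, where $w\le w'$ if $w$ is letterwise at most a subword of $w'$. Recall also that a finite product of well-quasi-orders is a well-quasi-order, and that every infinite sequence in a well-quasi-order has an infinite ascending subsequence. The following is a form of Cohen's theorem~\cite{Coh}; see also~\cite{NR}.

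\begin{lemma}\label{lem:cohen}
Let $E$ be a finite-dimensional vector space. Consider the families of subspaces of the spaces $E^{\otimes\nu}\otimes K[t_1,\dots,t_\nu]$, for $\nu\ge0$, which are stable under permuting the $\nu$ positions, multiplying by the $t_i$, and appending a tensor factor from $E$. These families satisfy the ascending chain condition.
\end{lemma}

\begin{proof}
Fix a basis $B$ of $E$. The monomials are the words of length $\nu$ over $B\times\mathbb N$, which we order lexicographically by means of a well-order of $B\times\mathbb N$ that is lexicographic itself. Raising the exponent at a given position and inserting a given letter at a given position preserve this order. So an embedding of words, with equal elements of $B$ and weakly larger exponents, yields a witness. Now apply Lemma~\ref{lem:witness} and Higman's lemma.
\end{proof}

\subsection{Polynomials vanishing on diagonals}

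Let $s\ge0$ be an integer. A polynomial, possibly in further variables, is \emph{$s$-flat} in $t_1,\dots,t_n$ if it vanishes whenever all but at most $s-1$ of $t_1,\dots,t_n$ are equal. For $s=0$ this is no condition.

\begin{lemma}\label{lem:flat}
Let $2s\le n$. Every polynomial which is $s$-flat in $t_1,\dots,t_n$ lies in the ideal generated by the products $(t_{i_1}-t_{j_1})\cdots(t_{i_s}-t_{j_s})$ with $2s$ distinct indices.
\end{lemma}

\begin{proof}
Write $\Delta(B)$ for the Vandermonde determinant in the variables indexed by $B$. By the theorem of Li and Li~\cite{LL}, the ideal of polynomials vanishing whenever $k+1$ of $t_1,\dots,t_n$ are equal is generated by the products $\Delta(B_1)\cdots\Delta(B_k)$, where $B_1,\dots,B_k$ partition $\{1,\dots,n\}$. We take $k=n-s\ge n/2$. Splitting a block replaces a product by a divisor of it, so we may assume that no block is empty. If a block $B$ has at least three elements, then another block is a singleton $\{z\}$, and expansion of determinants gives
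\[
\Delta(B)=\sum_{i\in B}\pm\,\Delta(B\setminus\{i\})\,t_i^{|B|-2}(t_i-t_z).
\]
This expresses the product through partitions with a smaller value of $\sum|B_i|^2$. We end with partitions whose blocks have one or two elements, and exactly $s$ blocks have two.
\end{proof}

Fix an integer $c\ge1$. For $\nu=2s+c$ with $s\ge0$, let $\mathcal B_c(\nu)$ be the space of tuples $(h_1,\dots,h_\nu)$ of polynomials in $t_1,\dots,t_\nu$ such that each $h_p$ is $s$-flat in the variables $t_i$ with $i\ne p$. A \emph{pair system} is a family of subspaces of the $\mathcal B_c(\nu)$ which is stable under simultaneous permutations of the variables and the components, under multiplication by the $t_i$, and under
\[
(h_1,\dots,h_\nu)\mapsto(t_{\nu+2}-t_{\nu+1})\,(h_1,\dots,h_\nu,0,0).
\]

\begin{proposition}\label{prop:pairs}
For every $c\ge1$, pair systems satisfy the ascending chain condition.
\end{proposition}

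\begin{proof}
Let $E$ have basis $e_1,e_2,\alpha,\beta$, where $\SL_2$ acts in the standard way on $e_1,e_2$ and fixes $\alpha,\beta$. Let $C(\nu)\subseteq E^{\otimes\nu}\otimes K[t_1,\dots,t_\nu]$ consist of the invariants with exactly $c-1$ factors $\alpha$ and one factor $\beta$. Let $\Pi$ be the natural projection onto $C(\nu)$. Put $\eta=e_1\otimes e_2-e_2\otimes e_1$. By the first fundamental theorem of invariant theory, the invariants in a tensor power of $\langle e_1,e_2\rangle$ are spanned by permutations of powers of $\eta$.

Map $C(\nu)$ to tuples of polynomials as follows: replace $e_1$ and $\alpha$ by $1$, replace $e_2$ at position $i$ by $t_i$, and replace $\beta$ at position $p$ by the $p$th unit vector. By Lemma~\ref{lem:flat}, the image contains $\mathcal B_c(\nu)$. So a pair system is determined by its preimage $S$, which is stable under permutations, the $t_i$, and appending $\eta$.

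Let $\widetilde S$ be the family generated by $S$ under the operations of Lemma~\ref{lem:cohen}. It is spanned by permutations of elements $f\otimes w$ with $f\in S$ and $w$ arbitrary. We have $\Pi(f\otimes w)=f\otimes\overline w$, where $\overline w$ is an invariant involving only $e_1$ and $e_2$, and this element lies in $S$. Hence $\Pi(\widetilde S)=S$, and Lemma~\ref{lem:cohen} gives the result.
\end{proof}

\section{Normal elements}\label{sec:normal}

A \emph{shear} is a substitution of the form $x_1\mapsto x_1+\lambda x_0$, $y_i\mapsto y_i+\lambda x_0$ or $y_i\mapsto y_i+\lambda x_1$, with $\lambda\in K$. An element of $M$ is \emph{normal of type} $(\rho,m,n)$ if it is fixed by all shears and is homogeneous of degree $m+\rho$ in $x_0$, of degree $m$ in $x_1$, of degree one in each of $y_1,\dots,y_n$, and of degree zero in all other letters.

\begin{lemma}\label{lem:normal}
If $N'\subsetneq N$ are submodules, then $N\setminus N'$ contains a normal element.
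\end{lemma}

\begin{proof}
The parts of $N$ and $N'$ in finitely many letters are polynomial representations of a general linear group, and hence semisimple. So $N\setminus N'$ contains a highest weight vector for the order $x_0,x_1,y_1,y_2,\dots$, and this vector is fixed by all shears. Linearise it completely in the letters $y_i$. The result is normal, and it generates the same submodule.
\end{proof}

\subsection{Hill coordinates}

Put $u=[x_0,x_1]$. On $\cP[u^{-1}]$ let $D=u\partial$ and $\widehat f=f/u$. Then
\[
\widehat{[f,g]}=\widehat f\,D\widehat g-\widehat g\,D\widehat f ,
\]
and $\Wr(f,g,h)$ equals the Wronskian of $\widehat f,\widehat g,\widehat h$ with respect to $D$. In particular $\widehat x_0D\widehat x_1-\widehat x_1D\widehat x_0=1$. Differentiating this, we find that $D^2\widehat x_i=q\,\widehat x_i$ for $i=0,1$, where $q=D\widehat x_1\,D^2\widehat x_0-D\widehat x_0\,D^2\widehat x_1$. Put
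\[
a=\widehat x_0,\qquad b=Da,\qquad r_i=D^2\widehat y_i-q\,\widehat y_i .
\]
Then $Db=qa$, $q=-\Wr(x_0,x_1,u)$ and $r_i=\Wr(x_0,x_1,y_i)$.

There are unique elements $\Psi,\chi,\Theta_v$ of $\cP[u^{-1}]$ with $\Theta_{x_0}=\Theta_{x_1}=0$ and
\begin{equation}\label{eq:marks}
\dot v=[\Psi,v]+\chi v+\Theta_v\qquad(v\in X).
\end{equation}
Indeed, for $v=x_0,x_1$ this is a linear system in $\Psi$ and $\chi-\partial\Psi$ with determinant $\pm u$. Put $\psi=\widehat\Psi$ and $\theta_i=\widehat\Theta_{y_i}$. We call $\psi,\chi,\theta_1,\theta_2,\dots$ the \emph{marks}. For a mark, for $q$ and for the $r_i$, a superscript $(k)$ denotes the image under $D^k$, and $k$ is the \emph{order} of the resulting element.

\begin{lemma}\label{lem:hill}
The elements $a,b,q^{(k)},r_i^{(k)},\psi^{(k)},\chi^{(k)},\theta_i^{(k)}$ are algebraically independent. Let $H$ be the ring they generate.
\begin{enumerate}[label=\textup{(\roman*)}]
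\item If $f\in F+M$ is fixed by all shears, then $\widehat f\in H$.
\item If $f$ is normal of type $(\rho,m,n)$, then every monomial of $\widehat f$ has the form
\begin{equation}\label{eq:monomial}
a^eb^l\cdot q^{(h_1)}\cdots q^{(h_j)}\cdot\prod_i r_i^{(k_i)}\cdot\mu^{(k)},
\end{equation}
where $\mu\in\{\psi,\chi,\theta_1,\dots,\theta_n\}$ and the product is over the $i\le n$ with $\theta_i\ne\mu$. If $\kappa$ is the sum of all the orders in~\eqref{eq:monomial}, then
\begin{equation}\label{eq:weight}
e+l=\rho\qquad\text{and}\qquad m-n-2j=\kappa-e+\gamma ,
\end{equation}
where $\gamma$ is $1$, $0$ or $-1$ according as $\mu$ is $\chi$, $\psi$ or some $\theta_i$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $G$ be the abstract differential algebra generated by symbols $X_0$, $X_1$, $Y_i$, $q$, $\psi$, $\chi$, $\theta_i$, subject to $X_0X_1'-X_1X_0'=1$ and $X_i''=qX_i$. As a ring, it is a polynomial ring over $K[\SL_2]=K[X_0,X_0',X_1,X_1']$ in the $Y_i$, the $Y_i'$, and all derivatives of $q$, $Y_i''-qY_i$, $\psi$, $\chi$ and $\theta_i$. There is an evident differential homomorphism $G\to(\cP[u^{-1}],D)$ with $X_i\mapsto\widehat x_i$ and $Y_i\mapsto\widehat y_i$. It has a left inverse, given by $x_i\mapsto X_i$, $y_i\mapsto Y_i$ and formula~\eqref{eq:marks}, which sends $u$ to $1$. So we may regard $G$ as a subring of $\cP[u^{-1}]$. This proves the independence, and $G$ contains $\widehat f$ for all $f\in F+M$.

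(i) The shears fix $u$, $q$, the $r_i$ and the marks, and they commute with $D$. Those which move $y_i$ translate $(Y_i,Y_i')$ by multiples of $(X_0,X_0')$ and $(X_1,X_1')$. These two vectors have determinant one, so an invariant does not involve $Y_i$ or $Y_i'$. The invariants of the remaining shears in $K[\SL_2]$ form the ring $K[X_0,X_0']=K[a,b]$.

(ii) Scaling all dotted variables, and scaling $y_i$ and $\dot y_i$, shows that the monomials have the stated form. The substitution $x_0\mapsto\lambda x_0$, $x_1\mapsto\lambda^{-1}x_1$ gives $e+l=\rho$. Finally, grade $G$ so that $D$ has weight $1$, the $X_i$ have weight $-1/2$, the elements $Y_i,\psi,\theta_i$ have weight $-1$, and $\chi$ and $q$ have weights $0$ and $2$. Then $r_i$ has weight $1$, and the images of $v$ and $\dot v$ have equal weights. The weight plus one is additive under brackets, so $\widehat f$ has weight $m+\rho/2-1$. The monomial~\eqref{eq:monomial} has weight $(l-e)/2+\kappa+2j+n+\gamma-1$. Equating the two gives~\eqref{eq:weight}.
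\end{proof}

By~\eqref{eq:weight}, a monomial determines its type, and there are finitely many monomials of each type. The \emph{excess} of a monomial $\fm$ is $\varepsilon(\fm)=m-n-2j$.

\subsection{An order on monomials}

Order the marks by $\psi<\chi<\theta_1<\theta_2<\cdots$. The \emph{level} of the monomial~\eqref{eq:monomial} is $(j,\mu,l)$. To compare two levels we look at these entries in turn: the higher level is the one with the smaller $j$, then the one with the larger $\mu$, then the one with the smaller $l$.

The \emph{list} of~\eqref{eq:monomial} is the weakly decreasing sequence formed by $h_1,\dots,h_j$, together with $k+1/2$ if $\mu=\chi$. Monomials of the same type are compared first by their levels. Within a level we compare the orders $k$ of the mark, unless the mark is $\chi$; then the tuples $(k_i)$, lexicographically; and then the lists, lexicographically. The \emph{leading monomial} and the \emph{excess} of a nonzero normal element $f$ are the largest monomial of $\widehat f$ and its excess. Note that the leading monomial has the least value of $j$ among the monomials of $\widehat f$.

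\section{Elements of large excess}\label{sec:large}

\subsection{Operators}

The \emph{bidegree} of a monomial of $H$ is the pair $(j,l)$ of its degrees in the variables $q^{(h)}$ and in $b$. Bidegrees are compared lexicographically. Let $\fq$ be the ideal generated by all $q^{(h)}$. On $H$ we have $D=D_0+D_1$. Here $D_0$ is the derivation which kills $a$ and $b$ and raises orders by one, so it preserves bidegrees. The derivation $D_1=b\,\partial/\partial a+qa\,\partial/\partial b$ strictly increases them.

Put $u_l=(-\ad x_0)^l(u)$ for $l\ge0$. By induction, $\widehat u_l\equiv b^l$ and $D\widehat u_l\equiv0$ modulo $\fq$. A \emph{step} is one of the elements $x_0,u_0,u_1,\dots$, all of which are fixed by the shears. A step $w$ acts on $F+M$ by $\ad w$, which is $\widehat wD-D\widehat w$ in Hill coordinates. It acts on $A$ by $w\partial=\widehat wD$. In both cases the component of least bidegree is $aD_0$ for $w=x_0$, and $b^lD_0$ for $w=u_l$.

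Call $\omega=a^eb^l$ \emph{$k$-admissible} if $e<k$, or if $e=k$ and $l=0$. Then some composition of $k$ steps has least component $\omega D_0^k$. If $\omega$ is $k$-admissible and $k=k_1+\dots+k_p$, then $\omega$ is a product of $k_i$-admissible monomials, one for each $i$.

In this section we allow the indices $i$ in~\eqref{eq:monomial}, and in the definition of normal elements, to run over any finite set. Fix a mark $\mu$. Let $\Lambda$ and $\Lambda_0$ be linear maps on the span of the monomials~\eqref{eq:monomial}, where $\Lambda_0$ preserves the mark $\mu$ and shifts bidegrees by $(j_0,l_0)$. We say that $\Lambda$ has \emph{symbol} $\Lambda_0$ at $\mu$ if the following holds for all $j$ and $l$. Modulo monomials of level lower than $(j+j_0,\mu,l+l_0)$, the map $\Lambda$ agrees with $\Lambda_0$ on the monomials of level $(j,\mu,l)$, and it vanishes on the monomials of lower level. Symbols at $\mu$ are compatible with composition, and with linear combinations having the same shift.

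Let $\pi_k$ be the derivation of $H$ which sends $q^{(h)}$ to $q^{(h+k)}$ and $\chi^{(h)}$ to $\chi^{(h+k)}$, and kills the other variables.

\begin{lemma}\label{lem:operators}
Let $\omega$ be $k$-admissible. Each of the following is the symbol at $\mu$ of a map induced by an operator which preserves normal elements and every submodule:
\begin{enumerate}[label=\textup{(\roman*)}]
\item multiplication by $\omega q^{(k)}$, or by $\omega r_i^{(k)}$ for a new index $i$;
\item $\omega D_0^k$;
\item raising the order of $r_i$ by $k+2$ and multiplying by $\omega$, provided that $\mu\ne\theta_i$;
\item $\omega\pi_{k+2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\omega=a^eb^l$, and choose $k$ steps whose composition has least component $\omega D_0^k$.

(i) Apply the steps to $q$ or to $r_i$. By Lemma~\ref{lem:A} the result lies in $A$. It is fixed by the shears, and we multiply by it.

(ii) Apply the steps to the element of $M$ itself.

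(iii) Let $w\in F$ be obtained by applying the steps to $r_iu$, and let $\sigma$ be the substitution $y_i\mapsto w$. As $w$ is linear in $y_i$ and fixed by the shears, $\sigma$ preserves normal elements. It commutes with $D$ and fixes $a,b,q,\psi,\chi$, as well as $r_{i'}$ and $\theta_{i'}$ for $i'\ne i$. The component of least bidegree of $\sigma(r_i)=(D^2-q)\widehat w$ is $\omega r_i^{(k+2)}$. So $\sigma$ behaves as required on the monomials whose mark is not $\theta_i$.

By~\eqref{eq:marks}, $u\,\sigma(\theta_i)=dw-[\Psi,w]-\chi w$. By Lemma~\ref{lem:hill}(i), $\sigma(\theta_i)$ lies in $H$, and it involves only the marks $\psi,\chi,\theta_i$. Consider a monomial with mark $\theta_i$ and of level lower than $(j,\mu,l')$. Since $\mu\ne\theta_i$, either its degree in the $q^{(h)}$ exceeds $j$, or this degree is $j$ and $\theta_i<\mu$. The map $\sigma$ neither decreases this degree nor increases the mark. So all monomials of the image have level lower than $(j,\mu,l'+l)$.

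(iv) Let $g\in A$ be obtained by applying the steps to $q$. It involves only $x_0$ and $x_1$, lies in $\fq$, and has least component $\omega q^{(k)}$. Let $\delta$ be the derivation commuting with $\partial$ such that $\delta v=gv$ and $\delta\dot v=d(gv)$ for every letter $v$. It preserves submodules and commutes with the shears, so it preserves normal elements.

We have $\delta u=2gu$. Hence $\widehat{\delta f}=\delta\widehat f+2g\widehat f$ for $f\in M$, and
\[
\delta D=D\delta+2gD,\qquad \delta\widehat v=-g\widehat v\quad(v\in X).
\]
It follows that $\delta(D\widehat v)=gD\widehat v-(Dg)\widehat v$ and $\delta(D^2\widehat v)=3gD^2\widehat v-(D^2g)\widehat v$. Therefore
\begin{equation}\label{eq:delta}
\delta a=-ga,\qquad \delta b=gb-(Dg)a,\qquad \delta q=4gq-D^2g,\qquad \delta r_i=3gr_i .
\end{equation}
Applying $\delta$ to~\eqref{eq:marks} gives
\[
(dg)v+g\Theta_v=[\delta\Psi,v]+(\Psi\,\partial g+\delta\chi)v+\delta\Theta_v .
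\]
By uniqueness, $\delta\Psi=0$, $\delta\Theta_v=g\Theta_v$ and $\delta\chi=dg-\Psi\,\partial g$. In particular $\delta\psi=-2g\psi$ and $\delta\theta_i=-g\theta_i$.

On differential polynomials in $x_0,x_1$, the map $d$ is the sum of two derivations commuting with $\partial$, given by $v\mapsto[\Psi,v]$ and by $v\mapsto\chi v$. The first acts on Lie polynomials as $\ad\Psi$, so it sends $g=(gu)/u$ to $\Psi\,\partial g$. Thus $\delta\chi$ is the image of $g$ under the second. This derivation obeys~\eqref{eq:delta} and the rule for $\delta D$, with $\chi$ in place of $g$, so it sends $q^{(h)}$ to $-\chi^{(h+2)}$ modulo $\fq$. Consequently $\delta\chi$ has mark $\chi$ and least component $-\omega\chi^{(k+2)}$.

We have shown that $f\mapsto\delta f$ preserves marks. All its contributions which contain $g$ or a derivative of $g$ as an additional factor raise the degree in the $q^{(h)}$. The remaining ones come from $q^{(h)}\mapsto-D^{h+2}g$ and $\chi^{(h)}\mapsto D^h\delta\chi$, and their least component is $-\omega\pi_{k+2}$. So $-\delta$ has the required symbol.
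\end{proof}

\subsection{A well-quasi-order on monomials}

We attach the following data to a monomial~\eqref{eq:monomial}.
\begin{enumerate}[label=\textup{(D\arabic*)}]
\item The kind of its mark ($\psi$, $\chi$ or $\theta$), and the triple $(e,l,k)$, with $k$ replaced by $0$ if the mark is $\chi$.
\item The word $k_1\cdots k_n$, with a special colour $*$ at position $p$ if the mark is $\theta_p$. Here $*$ is comparable only with itself, and one integer is below another if their difference lies in $2\mathbb N$.
\item The word over $\mathbb N^4$ whose letter in position $h=0,1,2,\dots$ records the multiplicities of $2h$, $2h+\frac12$, $2h+1$ and $2h+\frac32$ in the list. The word ends with its last nonzero letter.
\end{enumerate}
Write $\fm\preceq\fm'$ if the kinds agree, the triples are componentwise ordered, and both words of $\fm$ embed in those of $\fm'$. By Higman's lemma, $\preceq$ is a well-quasi-order.

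In what follows, witnesses are taken among the linear maps between spaces of normal elements which preserve every submodule.

\begin{proposition}\label{prop:large}
Let $\fm$ be the monomial~\eqref{eq:monomial}. If $\fm\preceq\fm'$ and $\varepsilon(\fm')>\varepsilon(\fm)+2(n+j+1)$, then there is a witness from $\fm$ to $\fm'$.
\end{proposition}

\begin{proof}
We use primes for the data of $\fm'$. First rename the letters $y_i$ by the increasing injection which embeds the words~(D2). This preserves the order on monomials. Because of the colour $*$, the monomials $\fm$ and $\fm'$ now have the same mark $\mu$.

Let $z_1\ge\dots\ge z_J$ be the list of $\fm$, so that $J\le j+1$. The embedding of the words~(D3) gives even integers $c_1\ge\dots\ge c_J\ge0$ such that the numbers $z_i+c_i$ form a sublist of the list of $\fm'$. The other entries of that list belong to factors $q^{(h)}$. Let $\Sigma$ be the operator on monomials with lists of length $J$ which adds $c_1,\dots,c_J$ to the entries in all $J!$ ways and sums the results. A monomial symmetric function with at most $J$ nonzero parts, all even, is a rational combination of products of at most $J$ power sums of positive even degrees. So $\Sigma$ is a combination of products of at most $J$ operators $\pi_h$ with $h\ge2$ and $\sum h=\sum c_i$.

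Let $\omega=a^{e'-e}b^{l'-l}$, and let $\Lambda_0$ be the following composition:
\begin{enumerate}[label=\textup{(\alph*)}]
\item apply $\Sigma$;
\item raise the order of each $r_i$ in $\fm$ by $k_i'-k_i$, which is zero or at least two;
\item if $\mu\ne\chi$, apply $D_0^{k'-k}$;
\item multiply by $\omega$ and by the remaining factors $q^{(h)}$ and $r_i^{(h)}$ of $\fm'$.
\end{enumerate}

We claim that $\Lambda_0$ sends an element of a single level with leading monomial $\fm$ to an element with leading monomial $\fm'$. For~(a), adding a permutation of $(c_i)$ to a decreasing list gives a list which is dominated by the termwise sum, and hence is lexicographically at most that sum. The termwise sum occurs with a positive coefficient, and it depends on the list in a strictly monotone way. For~(c), the leading term of the image of a monomial is obtained by differentiating the mark only. Operations~(b) and~(d) preserve the order within a level. This proves the claim.

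Now expand $\Sigma$ in~(a). Apart from the factor $\omega$, each resulting term of $\Lambda_0$ is a composition of the operations of Lemma~\ref{lem:operators}, with at most $n+J$ of them of types~(iii) and~(iv). Each of these two types raises $\kappa$ by two more than its number of steps, while types~(i) and~(ii) raise it by their number of steps. So the total number of steps is at least
\[
\kappa'-\kappa-2(n+J)=e'-e+\varepsilon(\fm')-\varepsilon(\fm)-2(n+J)>e'-e,
\]
by~\eqref{eq:weight}. Hence $\omega$ can be distributed admissibly among the operations. By Lemma~\ref{lem:operators}, each term is the symbol at $\mu$ of an operator which preserves submodules and normal elements. The corresponding linear combination $\Lambda$ has symbol $\Lambda_0$. Following $\Lambda$ by the projection onto the type of $\fm'$ gives a witness.
\end{proof}

\section{Elements of bounded excess}\label{sec:bounded}

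\subsection{Polynomials attached to multilinear elements}

Let $L(\nu)$ be the space of elements of $M$ which are multilinear in $y_1,\dots,y_\nu$, involve no other letter except $x_0$, and vanish under each substitution $y_i\mapsto x_0$. For $f\in L(\nu)$ write $f=f_0+\dots+f_\nu$, where $f_0$ is linear in $\dot x_0$ and $f_p$ is linear in $\dot y_p$ for $p\ge1$. Let $g_p$ be the polynomial obtained from $f_p$ by setting $x_0=1$ and replacing $\partial^ky_i$ and $\partial^k\dot y_i$ by $t_i^k$, and $\partial^k\dot x_0$ by $t_0^k$.

The polynomials $g_0,\dots,g_\nu$ determine $f$. Indeed, they determine $f|_{x_0=1}$, and $f/x_0$ is obtained from this by dividing each variable by $x_0$ and replacing $\part{}$ by $x_0\partial$.

Since $f$ vanishes under $y_i\mapsto x_0$, the polynomial $g_p$ with $p\ge1$ is divisible by $t_i$ for every $i\ne p$ in $\{1,\dots,\nu\}$. If $g_1=\dots=g_\nu=0$, then for the same reason $g_0$ is divisible by $t_1\cdots t_\nu$.

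Let $c\ge1$ and $\nu=2s+c$. Let $L_c(\nu)$ be the space of $f\in L(\nu)$ such that each $g_p$, for $0\le p\le\nu$, is $s$-flat in the variables $t_i$ with $i\notin\{0,p\}$. Let $L_c$ be the sum of these spaces.

\begin{lemma}\label{lem:Lc}
For every $c\ge1$ and every ascending chain of submodules $N_k$, the chain $N_k\cap L_c$ stabilises.
\end{lemma}

\begin{proof}
The following operations preserve every submodule, and we check that they preserve $L_c$.
\begin{itemize}
\item Permutations of $y_1,\dots,y_\nu$ permute the variables and the polynomials $g_1,\dots,g_\nu$.
\item The operator $\ad x_0$ multiplies $g_p$ by the sum of its variables.
\item The substitution $y_i\mapsto[x_0,y_i]$ multiplies $g_p$ by $t_i$ for $p\ge1$. It replaces $g_0$ by $t_ig_0+(t_i-t_0)\,g_i|_{t_i\mapsto t_i+t_0}$. The second summand is $s$-flat in $t_1,\dots,t_\nu$, because $g_i$ is $s$-flat in the variables other than $t_i$.
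\item Multiplication by $\Wr(x_0,y_{\nu+1},y_{\nu+2})$ multiplies every $g_p$ by $t_{\nu+1}t_{\nu+2}(t_{\nu+2}-t_{\nu+1})$, and the two new polynomials are zero. An $s$-flat polynomial becomes $(s+1)$-flat.
\end{itemize}

Let $N$ be a submodule. For $f\in N\cap L_c(\nu)$ and $p\ge1$ put $h_p=g_p/\prod_{i\ne p}t_i$. Dividing by variables does not affect flatness, since the subspaces in its definition lie in no coordinate hyperplane. So the tuples $(h_1,\dots,h_\nu)$ form a pair system in $\mathcal B_c$.

Next consider those $f\in N\cap L_c(\nu)$ with $g_1=\dots=g_\nu=0$, and put $h_0=g_0/(t_1\cdots t_\nu)$. The spaces of these polynomials are stable under permutations of $t_1,\dots,t_\nu$ and under multiplication by $t_{\nu+2}-t_{\nu+1}$. By the second and third operations, they are also stable under multiplication by each of $t_0,\dots,t_\nu$. Take the tuples of length $\nu+1$ whose $p$th entry is such a polynomial, with the $p$th variable in the role of $t_0$. They form a pair system in $\mathcal B_{c+1}$.

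By Proposition~\ref{prop:pairs}, both pair systems are eventually constant along the chain $N_k$. They describe the image and the kernel of the map $f\mapsto(g_1,\dots,g_\nu)$ on $N_k\cap L_c$, so this chain stabilises.
\end{proof}

Let $f$ be normal of type $(\rho,m,n)$, and put $\nu=m+n$. Let $\widetilde f$ be its complete linearisation in $x_1$, with new letters $y_{n+1},\dots,y_\nu$. Then $\widetilde f\in L(\nu)$, and $\widetilde f$ generates the same submodule as $f$.

\begin{lemma}\label{lem:vanishing}
Let $C\ge0$. If $f$ has excess at most $C$ and $\nu\ge1$, then $\widetilde f\in L_c$ for some $c$ with $1\le c\le C+5$.
\end{lemma}

\begin{proof}
Let $j$ be the least degree in the $q^{(h)}$ of a monomial of $\widehat f$, so that $m-n-2j\le C$. Fix $p$, and let $S\subseteq\{1,\dots,\nu\}\setminus\{p\}$ have at least $m-j+2$ elements. We show that the polynomial $g_p$ of $\widetilde f$ vanishes if $t_i=\tau$ for all $i\in S$. It suffices to take all $t_i$ in $K$, with $\tau\ne0$.

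Let $s_1$ be the number of elements of $S$ greater than $n$, and let $s_2=|S|-s_1$. Evaluate $f$ in the ring of formal power series in $x$ and in parameters $\epsilon_i$, with $\partial=d/dx$, at
\[
x_0=1,\qquad x_1=e^{\tau x}+\sum_{i>n,\ i\notin S\cup\{p\}}\epsilon_i\,e^{t_ix},\qquad y_i=e^{t_ix}\quad(i\le n).
\]
Set all dotted variables equal to zero except one, which is set equal to $e^{t_px}$. This is $\dot x_0$ if $p=0$, it is $\dot y_p$ if $1\le p\le n$, and it is $\dot x_1$ if $p>n$. Up to a nonzero factor, the value of $g_p$ is the coefficient of $\prod\epsilon_i$ in the result at $x=0$. There are at most $m-s_1$ parameters $\epsilon_i$.

Let $\mathfrak e$ be the ideal generated by the $\epsilon_i$. Modulo $\mathfrak e$ we have $u=\tau x_1$, so $u$ is invertible and $q=-\Wr(x_0,x_1,u)\in\mathfrak e$. Likewise $r_i=\Wr(x_0,x_1,y_i)\in\mathfrak e$ for the $s_2$ indices $i\le n$ in $S$. The ideal $\mathfrak e$ is stable under $D$, so~\eqref{eq:monomial} shows that $f=u\widehat f$ lies in $\mathfrak e^{\,j+s_2-1}$. As $j+s_2-1>m-s_1$, the coefficient vanishes.

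If $s\ge1$ and all but at most $s-1$ of the variables $t_i$ with $i\notin\{0,p\}$ are equal, then at least $\nu-s$ of them are equal. So $g_p$ is $s$-flat whenever $\nu-s\ge m-j+2$, that is, whenever $s\le n+j-2$. Since $\nu\le2(n+j)+C$, we may take $s=\max\{0,\lfloor(\nu-C-4)/2\rfloor\}$. Then $c=\nu-2s$ satisfies $1\le c\le C+5$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:module}}

\begin{proof}
Suppose that $N_0\subsetneq N_1\subsetneq\cdots$ are submodules. By Lemma~\ref{lem:normal}, their spaces of normal elements form a strictly ascending chain of systems, for the linear maps that preserve every submodule. Lemma~\ref{lem:witness} gives normal elements $f_k\in N_k\setminus N_{k-1}$, with leading monomials $\fm_k$, such that there is no witness from $\fm_i$ to $\fm_k$ for $i<k$.

Let $C\ge0$. We claim that only finitely many $f_k$ have excess at most $C$. Those with $m=n=0$ are multiples of elements $(\ad x_0)^\rho(\dot x_0)$, and their values of $\rho$ strictly decrease with $k$. So there are finitely many of them. For each of the others, Lemma~\ref{lem:vanishing} shows that $N_k\cap L_c\ne N_{k-1}\cap L_c$ for some $c\le C+5$. By Lemma~\ref{lem:Lc}, this happens for only finitely many $k$.

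Hence $\varepsilon(\fm_k)\to\infty$. Since $\preceq$ is a well-quasi-order, there is an index $i$ such that $\fm_i\preceq\fm_k$ for infinitely many $k$. For a sufficiently large such $k$, Proposition~\ref{prop:large} provides a witness from $\fm_i$ to $\fm_k$. This is a contradiction.
\end{proof}

\section{Concluding remarks}\label{sec:conclusion}

\subsection*{An explicit basis}

Theorem~\ref{thm:main} shows that the identities of $W_1$ follow from those of degree at most some constant. The argument uses Higman's lemma and gives no value for this constant. The following classical question therefore remains open.

\begin{question}
Do all identities of $W_1$ follow from the standard identity~\eqref{eq:standard}? If not, what is the least possible maximum degree of a basis?
\end{question}

\subsection*{Vector fields in several variables}

The reduction in Section~\ref{sec:reduction} does not depend on the particular bracket. For any Lie algebra, it deduces the finite basis property from the Noetherianity of the corresponding module of differentials. Our proof of Theorem~\ref{thm:module}, however, uses that two generic vector fields on the line can be brought to Hill's normal form, and we do not know a substitute for this in higher dimensions.

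\begin{question}
Is the Lie algebra $W_n$ of polynomial vector fields in $n\ge2$ variables finitely based?
\end{question}

\end{document}
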